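\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}

\title{Collapsing of Tian--Yau Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sr}{S^{\mathrm{reg}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{abstract}
Let $(Y_t,D_t)$ be an algebraic family of Fano $n$-folds with smooth anti-canonical divisors, where $D_t$ tends to a large complex structure limit. We prove that the rescaled Tian--Yau metrics on $Y_t\setminus D_t$ have a unique pointed Gromov--Hausdorff limit, and that this limit is homeomorphic to the skeleton of the pair. On an open set of full measure the limit is a real Monge--Amp\`ere metric, and over this set the Tian--Yau spaces are fibred by special Lagrangian tori. This proves the metric Strominger--Yau--Zaslow conjecture for Tian--Yau spaces. It extends to all dimensions the collapsing of $ALH^*$-gravitational instantons found by Lin--Takahashi.
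\end{abstract}
\maketitle

\section{Introduction}

A Tian--Yau space is the complement $X=Y\setminus D$ of a smooth anti-canonical divisor in a Fano manifold of dimension $n\geq2$, equipped with the complete Ricci-flat K\"ahler metric of \cite{TY}. For $n=2$ it is an $ALH^*$-gravitational instanton. In any dimension, mirror symmetry for $Y$ is expected to come from the geometry of $X$ \cite{Aur}. When $D$ is close to a large complex structure limit there are two predictions:
\begin{enumerate}
\item Most of $X$ is fibred by special Lagrangian tori (Strominger--Yau--Zaslow \cite{SYZ}).
\item After rescaling, $X$ is Gromov--Hausdorff close to an $n$-dimensional skeleton carrying a real Monge--Amp\`ere metric with singularities (Kontsevich--Soibelman \cite{KS}, Gross--Wilson \cite{GW}).
\end{enumerate}
For surfaces the first prediction holds in a strong form.

\begin{thm}[Collins--Jacob--Lin \cite{CJL}]
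A Tian--Yau surface admits a special Lagrangian torus fibration over $\R^2$.
\end{thm}

The second is the starting point of this paper.

\begin{thm}[Lin--Takahashi \cite{LT}]\label{thm:LT}
Suppose that del Pezzo surfaces $Y_i$ converge to a smooth one, and that $D_i$ converges to an irreducible nodal curve. For suitable scalings and base points, the Tian--Yau metrics on $Y_i\setminus D_i$ converge to a plane with a singular special K\"ahler metric.
\end{thm}

Both results rely on hyperK\"ahler rotation, and the second also on an approximate solution glued from Ooguri--Vafa metrics. Neither tool is available for $n\geq3$. For compact Calabi--Yau manifolds, prediction (1) was recently proved by Y.~Li \cite{Li1,Li2,Li3} using a theorem of Blum--Liu \cite{BL}. That work does not treat non-compact manifolds, and it does not identify the Gromov--Hausdorff limit. This leaves the following question.

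\begin{que}
Do Tian--Yau spaces of arbitrary dimension collapse at a large complex structure limit, and what is the limit?
\end{que}

Let $(Y_t,D_t)$ be an algebraic family of pairs as above over a punctured curve, with local parameter $t$. We say that it \emph{converges to a large complex structure limit} if the essential skeleton of the Calabi--Yau family $D_t$ has the maximal dimension $n-1$. Examples are $\mathbb P^n$ with $D_t=\{z_0\cdots z_n+tF=0\}$ for general $F$, and del Pezzo surfaces with $j(D_t)\to\infty$. The surfaces, or more generally the $Y_t$, are allowed to degenerate as well.

Put $T=-\log|t|$ and $X_t=Y_t\setminus D_t$. The skeleton $S$ of the pair is a non-compact polyhedral complex of dimension $n$, with a Lebesgue measure $dx$. Let $S^\circ$ be the union of its open $n$-cells. Over compact subsets of $S^\circ$ there are torus bundles $\Log$, whose total spaces lie in $X_t$. We scale the Tian--Yau metric $g_t$ by
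\[
\omega_t^n/n!=(2T^2)^{-n}\,i^{n^2}\Omega_t\wedge\bar\Omega_t ,
\]
and put $\mu_t=(T/2\pi)^n\operatorname{vol}_{g_t}$. Section \ref{sec:TY} defines $S$, $\Log$ and the normalized volume form $\Omega_t$.

\begin{thm}\label{main}
Suppose that $(Y_t,D_t)$ converges to a large complex structure limit. There are a continuous function $u$ on $S$, convex on each cell, and an open set $\Sr\subset S^\circ$ of full measure, with the following properties. Fix $x_0\in\Sr$ and points $p_t\in\Log^{-1}(x_0)$.
\begin{enumerate}
\item On $\Sr$ the function $u$ is smooth and $\det D^2u=1$. Over any compact $K\subset\Sr$, the metric $g_t$ is asymptotic in $C^\infty$ to the semi-flat metric of $u$. For small $t$, an open set containing $\Log^{-1}(K)$ is fibred by special Lagrangian tori. Given $R,\delta>0$, one can choose $K$ so that this set contains all but a fraction $\delta$ of the volume of $B(p_t,R)$.
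\item As $t\to0$, the spaces $(X_t,g_t,\mu_t,p_t)$ converge in the pointed measured Gromov--Hausdorff sense to $(S,d,dx,x_0)$. Here $d$ is a complete length metric which induces the polyhedral topology of $S$. On $\Sr$ it agrees locally with the Hessian metric $D^2u$.
\item The limit is an $RCD(0,n)$ space, and $dx$ is its $n$-dimensional Hausdorff measure.
\end{enumerate}
\end{thm}

No subsequence is taken, and $d$ is given in terms of $u$ by formula \eqref{eq:d}. Part (1) also determines the limits at all finer scales.

\begin{cor}\label{cor:scales}
Let $c_t\to\infty$. Then $(X_t,c_t^2g_t,p_t)$ converges to $\R^n$, to a flat $\R^n\times T^n$, or to $\R^{2n}$, according as $c_t/T$ tends to $0$, to a positive number, or to $\infty$.
\end{cor}

For $n=2$ the last two limits are the ones conjectured in \cite[Section 5]{LT}, obtained here for base points over $\Sr$.

We now comment on the proof, which uses no approximate solution. The potential is unbounded and the volume is infinite, so the compact theory gives neither an $L^\infty$ estimate nor uniqueness of the limit. We obtain the estimate from barriers and a self-improving inequality, and uniqueness from the subquadratic volume growth. For part (1) we adapt Li's use of valuatively independent bases, envelopes and Savin's theorem \cite{Li1,Li2,Li3}.

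Part (2) needs further ideas, because $\Sr$ need not be connected. We recover distances by approximating Lipschitz functions by differences of plurisubharmonic functions, with an energy computation in the spirit of \cite{BBGZ}. We identify the topology by a three-circle inequality on almost conical balls. This combines the estimates of Cheeger--Colding \cite{CC} with the counting of scales in \cite{CN}. Three-circle theorems under bisectional curvature bounds are due to G.~Liu \cite{Liu}. Remark \ref{rk:limits} lists what we do not prove.

Section \ref{sec:TY} sets up the local models and the tropical functions on $S$. Barriers are built in Section \ref{sec:barriers} and used for the a priori estimates in Section \ref{sec:apriori}. Section \ref{sec:generic} treats the generic region. In Section \ref{sec:limit} we determine the Gromov--Hausdorff limit and state a conjecture.

\section{Tian--Yau Spaces}\label{sec:TY}

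Throughout, $t$ is small, and $C$ denotes constants independent of $t$. A quantity is \emph{tame} if it is bounded by $|t|^{-C}$. We write psh for plurisubharmonic, and put $dd^c=2i\partial\bar\partial$ and
\[
\MA(v)=\frac1{n!}\Big(\frac T{2\pi}dd^cv\Big)^n,\qquad \mu_t=(4\pi T)^{-n}i^{n^2}\Omega_t\wedge\bar\Omega_t .
\]
We use the standard facts of Bedford--Taylor theory from \cite{GZ}.

\subsection{Local Models}
\subsubsection{The skeleton and semi-flat metrics}
A finite base change only multiplies $T$ by a constant. After one, the family has a smooth projective model $\pi:\cY\to\mathcal C$ such that $\cY_0$ is reduced and $\cY_0+\cD$ has simple normal crossings, where $\cD$ is the closure of $D$. Let $\Omega$ generate $\pi_*\omega_{\cY/\mathcal C}(\cD)$ near $0$. The sheaf $R^1\pi_*\omega_{\cY/\mathcal C}$ is torsion free \cite{Kol1} and generically zero, so it vanishes. Hence $\operatorname{Res}\Omega$ generates $\pi_*\omega_{\cD/\mathcal C}$. By maximality and \cite{BJ}, $T^{1-n}\int_{D_t}|\operatorname{Res}\Omega_t|^2$ has a positive limit.

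A \emph{corner} is a point where $n+1$ components of $\cY_0+\cD$ meet and $\Omega$ does not vanish. Choose rational local equations $z_0,\dots,z_n$ of these components such that either $t=z_0\cdots z_n$, or $t=z_0\cdots z_{n-1}$ and $\cD=\{z_n=0\}$. The monomial valuations $v$ at the corner with $v(t)=1$ form a \emph{cell}, with coordinates $x_i=v(z_i)$ for $1\le i\le n$. In the first case the cell is a simplex, and we put $r=0$. In the second it is a simplex times a half-line, and we put $r=x_n$.

The skeleton of the pair is computed by a minimal dlt model \cite{NX,BM}, whose minimal log canonical centres are $\mathbb P^1$-linked \cite[Theorem 4.40]{Kol2}. Applied to that model and to its strata, this gives the following standard facts.
\begin{itemize}
\item The skeleton is the union $S$ of the cells, and it is connected.
\item Two cells through a point are joined by a chain of cells through that point in which consecutive cells share a facet.
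\item The residues of $\Omega$ at the corners agree up to sign (compare \cite[Theorem 7.1]{BJ}).
\end{itemize}
We scale $\Omega$ so that these residues are $\pm1$. We write $S^A=\{r\le A\}$.

Near a corner put $\zeta_i=x_i+iy_i=-T^{-1}\log z_i$ and $\Log=(x_1,\dots,x_n)$. Over a compact subset of the open cell, the $y_i$ have period $2\pi/T$, and
\[
\Omega_t=\pm(1+O(|t|^c))\,d\log z_1\wedge\dots\wedge d\log z_n
\]
for some $c>0$. A smooth convex function $u(x)$ with $\det D^2u=1$ defines the \emph{semi-flat metric} $\sum u_{ik}(dx_idx_k+dy_idy_k)$, whose K\"ahler form is $dd^cu$. Smooth convergence over $S^\circ$ always refers to the coordinates $\zeta$.

Let $L=\mathcal O(D)$ and $V=(L^n)/n!$. Let $\cA$ be the ring of regular functions on the generic fibre of $Y\setminus D$, and let $\cA_k$ consist of those with a pole of order at most $k$. Choose $k_0$ with $k_0L$ very ample, and a basis $f_0=1,f_1,\dots$ of $\cA_{k_0}$. Put
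\[
\rho=\frac1{2k_0T}\log\sum|f_i|^2\ge0,\qquad \omega_{FS}=T\,dd^c\rho,\qquad \nu_t=\MA(\rho),\qquad X_t^A=\{\rho\le A\}.
\]
Then $\omega_{FS}$ is a K\"ahler form on $Y_t$, and $\nu_t$ has mass $V$. By the \L{}ojasiewicz inequality, each point of $Y_t$ is the centre of a coordinate ball in which $D_t$ is empty or a hyperplane, and in which the following have tame derivatives of each fixed order: $\omega_{FS}$, its inverse, a local potential for it, the coefficient of $\Omega_t$ with the pole removed, and the inverse of that coefficient. In particular $\mu_t/(e^{2T\rho}\nu_t)$ and its inverse are tame.

The usual computation of volumes in normal crossing coordinates \cite{BJ} gives $\mu_t(X_t^A)\le C(1+A)$. Over compact subsets of $S^\circ$ we have $\Log_*\mu_t\to dx$ and $|\rho-r|\le C$, with $C$ independent of the subset. Moreover, given $A$, $\delta>0$ and an open set $U\subset S^\circ$ of full measure, there is a compact $K\subset U$ with
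\begin{equation}\label{eq:exh}
\limsup_{t\to0}\mu_t\big(X_t^A\setminus\Log^{-1}(K)\big)\le\delta .
\end{equation}

Let $\cL_\lambda$ be the set of psh functions $v$ on $X_t$ with $v-\lambda\rho$ bounded above. These are the semipositive singular metrics on $\lambda L$ over $Y_t$. If $v-\lambda\rho$ is bounded, then $\MA(v)$ has mass $\lambda^nV$. Suppose that $v$ is psh, and that $\ell=\lambda\rho-c$ with $\lambda>0$ exceeds $v$ on some level set $\{\rho=A\}$. The \emph{truncation} of $v$ by $\ell$ is the element of $\cL_\lambda$ which equals $\max(v,\ell)$ on $X_t^A$ and $\ell$ outside.

\subsubsection{The Calabi ansatz}
Let $\gamma=\omega_{FS}+T\,dd^c\chi$ be the Ricci-flat metric on $D_t$. By Li \cite[Theorem 1.2]{Li2}, the functions $\chi$ can be normalized to converge in the $C^0$-hybrid topology as $t\to0$. Call a point of an open cell \emph{generic} if its coordinates and $1$ are linearly independent over $\mathbb Q$. We need two consequences of Li's theorem: $|\chi|\le C$, and $\chi$ converges uniformly to a constant on the torus over each generic point of the skeleton of $D$.

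\begin{lem}
The function $\chi$ has a smooth extension to $Y_t$ with $|\chi|\le C$ and with tame $C^{2,1/2}$ norm.
\end{lem}
\begin{proof}
Apply the Chern--Lu inequality to the embedding of $(D_t,\gamma)$ in projective space. The maximum principle for $\log\tr_\gamma\omega_{FS}-CT\chi$ shows that $\tr_\gamma\omega_{FS}$ is tame. The ratio of the volume forms is tame, so $\tr_{\omega_{FS}}\gamma$ is tame too. Calabi's third order estimate depends polynomially on these bounds \cite[Theorem 1.1]{SW}, so the first derivatives of $\gamma$ are tame. Now use the Schauder estimate for the flat Laplacian in the coordinate balls, and extend with a partition of unity.
\end{proof}

Put $\xi=\rho+\chi$ and $\gamma=T\,dd^c\xi$ on $Y_t$. For a function $F$ of one variable,
\[
(dd^cF(\xi))^n=\big((F')^n\big)'\,d\xi\wedge d^c\xi\wedge(dd^c\xi)^{n-1}+(F')^n(dd^c\xi)^n .
\]
Near $D_t$, the function $T\xi$ is $-\log$ of the modulus of a local equation of $D_t$, plus a function with tame $C^{2,1/2}$ norm. On $D_t$ the form $\gamma^{n-1}$ is a constant multiple of $|\operatorname{Res}\Omega_t|^2$. Therefore there is $\xi_0$, independent of $t$, such that on $\{\xi\ge\xi_0\}$
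\begin{equation}\label{eq:ansatz}
\MA(F(\xi))=\Big(\beta_t^{-1}\big((F')^n\big)'(1+E_1)+(F')^nE_2\Big)\mu_t,\qquad |E_1|+|E_2|\le e^{-T\xi/4}.
\end{equation}
The errors $E_i$ do not depend on $F$. The constant $\beta_t$ is a fixed multiple of $T^{1-n}\int_{D_t}|\operatorname{Res}\Omega_t|^2$, so it has a positive limit. On the same region $d\xi\neq0$, and $\gamma$ is positive on $\ker\partial\xi$. The Calabi ansatz is $F_b(\xi)$, where
\[
F_b(\xi)=\tfrac n{n+1}\beta_t^{1/n}(\xi+b)^{1+1/n}.
\]

\begin{thm}[\cite{TY,Hein}, {\cite[Section 3]{HSVZ}}]\label{thm:TY}
For each $t$ there are a constant $a_t$ and a smooth strictly psh function $u_t$ on $X_t$ with $\MA(u_t)=\mu_t$, such that $\omega_t=dd^cu_t$ is complete and $u_t-F_{a_t}(\xi)$ is bounded at infinity. The first two derivatives of this difference, measured in the Calabi metric, decay faster than any power of $\xi$.
\end{thm}

This is the metric $g_t$. The theorem claims no uniformity in $t$.

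\subsection{Tropical Functions}
For $0\ne f\in\cA$ and $x\in S$, let $\tau_f(x)$ be minus the value of the valuation $x$ on $f$. Near a corner write $f=\sum c_{l,m}t^lz^{-m}$ with $m\in\mathbb Z^n$. Then
\[
\tau_f(x)=\max\{\langle m,x\rangle-l:\ c_{l,m}\ne0\}.
\]
So $\tau_f$ is continuous on $S$, and convex and piecewise affine on cells. Over compact subsets of an open set where $\tau_f$ is affine, $f$ equals one monomial times $1+o(1)$. This applies near any generic point $x$, and we write $m_x(f)$ for the slope there. The slopes $m_x(f)$ generate $\mathbb Z^n$, since each $z_i$ is a quotient of elements of $\cA$. If $f$ has a pole of order exactly $k$, then $\tau_f-kr$ is bounded on $S$.

A \emph{tropical monomial} is a function $k^{-1}\tau_f+c$, and its \emph{lift} to $X_t$ is the psh function $(kT)^{-1}\log|f|+c$. A \emph{tropical polynomial} $P$ is a finite maximum of tropical monomials, and its lift $P_t$ is the maximum of their lifts. We have $P_t\le C(1+\rho)$, with $C$ depending on $P$.

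\begin{thm}[Blum--Liu {\cite[Theorem 1.3]{BL}}]\label{thm:BL}
For all sufficiently divisible $k$, the space $\cA_k$ has a basis $\theta_\alpha$ such that $\tau_{\sum c_\alpha\theta_\alpha}=\max_\alpha\tau_{c_\alpha\theta_\alpha}$ on $S$, for all coefficients $c_\alpha$ in the function field of $\mathcal C$.
\end{thm}

The theorem is stated in \cite{BL} over $\mathbb C(\!(t)\!)$. One can approximate each $\theta_\alpha$ to high order in $t$ by an algebraic element with the same pole order. The error $e$ then satisfies $\tau_e<\tau_{\theta_\alpha}$ on all of $S$, so the property persists.

At a generic point $x$ the slopes $m_x(\theta_\alpha)$ are distinct, since otherwise two leading terms could be made to cancel. This has the following consequence.

\begin{lem}\label{lem:VI}
Suppose that $x$ is generic and $m_x(f)=m_x(g)$. Then there is $\theta\in\cA$ such that
\[
\tau_\theta-\tau_\theta(x)\le\min\big(\tau_f-\tau_f(x),\ \tau_g-\tau_g(x)\big)\quad\text{on }S .
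\]
\end{lem}
\begin{proof}
Expand $f$ and $g$ in one basis as in Theorem \ref{thm:BL}. In both expansions the leading term at $x$ comes from the unique basis element $\theta$ with $m_x(\theta)=m_x(f)$. If $c$ is its coefficient in $f$, then $\tau_{c\theta}\le\tau_f$, with equality at $x$. The same holds for $g$.
\end{proof}

\section{Construction of Barriers}\label{sec:barriers}

\subsection{Barriers at the End}
\begin{lem}
We have $|a_t|\le C$.
\end{lem}
\begin{proof}
Let $s\geq\xi_0$. The Stokes boundary term of $\MA(F(\xi))$ on $\{\xi=s\}$ is $F'(s)^n\int_{\xi\le s}\MA(\xi)$. By \eqref{eq:ansatz} and the volume bound, this equals $F'(s)^n(V+O(e^{-s}))$. Theorem \ref{thm:TY} therefore gives, for fixed $t$,
\[
\mu_t\{\xi\le s\}=V\beta_t(s+a_t)+o(1)\qquad\text{as }s\to\infty .
\]
The same computation for $F_0$, together with \eqref{eq:ansatz}, gives $\mu_t\{\xi_0\le\xi\le s\}=V\beta_ts+O(1)$ uniformly in $t$. Since $\mu_t\{\xi\le\xi_0\}\le C$, the lemma follows.
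\end{proof}

Enlarge $\xi_0$ so that $\xi_0\ge|a_t|+3$. For $|b|\le\xi_0$, define $F_b^\pm$ by
\[
\big((F_b^\pm)'\big)^n=\beta_t(\xi+b\mp e^{-\xi}),\qquad F_b^\pm-F_b\to0\ \text{ as }\xi\to\infty .
\]

\begin{lem}\label{lem:end}
The functions $F_b^+(\xi)-u_t$ and $u_t-F_b^-(\xi)$ have no local maximum in the region where $\xi>\xi_0$ and $\xi+b>e^{-\xi}$.
\end{lem}
\begin{proof}
By \eqref{eq:ansatz}, $\MA(F_b^+(\xi))>\mu_t>\MA(F_b^-(\xi))$ in this region. The form $dd^cF_b^+(\xi)$ is positive on $\ker\partial\xi$ and has positive determinant, so it is positive. At a local maximum we would have $0<dd^cF_b^+(\xi)\le\omega_t$ in the first case, and $\omega_t\le dd^cF_b^-(\xi)$ in the second. Both contradict $\MA(u_t)=\mu_t$.
\end{proof}

\subsection{Barriers on Small Sets}
Put $k_1=nk_0$.

\begin{lem}\label{lem:OT}
Let $k\geq1$ be an integer, $v\in\cL_k$ and $q\in X_t$. There is a regular function $f$ on $X_t$, with a pole of order at most $k+k_1$, such that
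\[
|f(q)|=e^{T(v+k_1\rho)(q)},\qquad \int_{X_t}|f|^2e^{-2T(v+k_1\rho)}\,d\nu_t\le|t|^{-C}.
\]
The constant $C$ is independent of $k$, $v$ and $q$.
\end{lem}
\begin{proof}
Extend the prescribed value from $q$ to a coordinate ball by the Ohsawa--Takegoshi theorem, and cut off. Solve the $\bar\partial$-equation for $(n,1)$-forms with values in $(k+k_1+1)L$. Use the weight $e^{-2T(v+(k_1+1)\rho)}d_q^{-2n}$, where $d_q$ is the chordal distance from $q$ in projective space. Its curvature is at least $\omega_{FS}$, and the solution vanishes at $q$. The constants come only from the coordinate ball, the cut-off and the isomorphism $K_{Y_t}\cong-L$. They are tame and independent of $k$, $v$ and $q$.
\end{proof}

The next lemma is a variant of Li's uniform Skoda estimate \cite[Section 2.1]{Li1}.

\begin{lem}\label{lem:Skoda}
There is $\alpha>0$ such that $\int e^{-\alpha T(v-\rho)}d\nu_t\le|t|^{-C}$ for all $v\in\cL_1$ with $\sup(v-\rho)=0$. Consequently, for each $A$ there is $C_A$ such that for all $\lambda>0$ and $v\in\cL_\lambda$,
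\begin{equation}\label{eq:Skoda}
\mu_t\big(X_t^A\cap\{v\le\sup(v-\lambda\rho)-C_A\lambda\}\big)\le|t| .
\end{equation}
\end{lem}
\begin{proof}
Apply Lemma \ref{lem:OT} at a point where $T(v-\rho)\ge-1$. We get a section $f$ of $(1+k_1)L$ whose Fubini--Study norm $\|f\|$ has supremum at least $e^{-1}$, and for which $\int\|f\|^2e^{-2T(v-\rho)}d\nu_t$ is tame.

The vanishing order of a non-zero section of this bundle at any point is bounded by a number $N$ depending only on the degrees. By the \L{}ojasiewicz inequality, the $N$-jet of $f/\sup\|f\|$ has size at least $|t|^C$ at every point. So on every ball of radius $|t|^{C'}$, some directional derivative of order at most $N$ of its real or imaginary part stays above $|t|^{C''}$ in modulus. The one-variable sublevel set estimate now shows that $\int\|f\|^{-1/2N}d\nu_t$ is tame. H\"older's inequality gives the first claim. The second follows by Chebyshev's inequality, because $\mu_t/\nu_t$ is tame on $X_t^A$ and $\rho\geq0$.
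\end{proof}

\begin{lem}\label{lem:small}
For each $A$ there is $C_A$ with the following property. Let $\delta>0$, let $t$ be small in terms of $\delta$, and let $E\subset X_t^A$ be compact with $\mu_t(E)<\delta^nV$. Then there is a smooth psh function $\psi$ with
\[
\delta(\rho+1)\le\psi\le\delta(\rho+C_A),\qquad \MA(\psi)>\mu_t\ \text{ on }E .
\]
\end{lem}
\begin{proof}
Take a cut-off function $\eta$ supported in $X_t^{A+1}$, with $\eta=1$ on $E$ and $\int\eta\,d\mu_t<\delta^nV$. By Yau's theorem on $Y_t$ we can solve $\MA(\psi)=\eta\mu_t+c\nu_t$ with $\psi-\delta\rho$ smooth on $Y_t$. Here $c>0$ is chosen to make the total mass $\delta^nV$.

The probability measure $m=\MA(\psi)/(\delta^nV)$ is at most $|t|^{-C_A}\nu_t$ once $|t|\le\delta^n$. For $v$ as in Lemma \ref{lem:Skoda}, Jensen's inequality gives
\[
\int e^{-\alpha(v-\rho)}dm\le\Big(\int e^{-\alpha T(v-\rho)}dm\Big)^{1/T}\le C_A .
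\]
Ko\l{}odziej's $L^\infty$ bound depends only on $n$ and on the two constants in this inequality \cite[Section 2.2]{Li1}. So the oscillation of $\psi/\delta-\rho$ is at most $C_A$. It remains to add a constant to $\psi$.
\end{proof}

\section{A Priori Estimates}\label{sec:apriori}

\begin{thm}\label{thm:C0}
Normalize $\inf u_t=1$. Then $u_t\le C$ on $\{\xi\le\xi_0\}$, and
\[
|u_t-F_{a_t}(\xi)|\le C\quad\text{on }\{\xi\ge\xi_0\}.
\]
In particular $\big|u_t-\frac n{n+1}\beta_t^{1/n}\rho^{1+1/n}\big|\le C(1+\rho^{1/n})$ on $X_t$.
\end{thm}
\begin{proof}
Write $a=a_t$, and normalize for the moment by $\max_{\xi\le\xi_0}u_t=0$. There are three steps.

\textbf{Step 1.} For $0<\eps<1$, the function $u_t-F^-_{a+\eps}(\xi)$ tends to $-\infty$ at infinity. By Lemma \ref{lem:end}, its maximum over $\{\xi\ge\xi_0\}$ is attained on the boundary. Letting $\eps\to0$ gives $u_t\le F_a(\xi)+C$ on this set. Hence $u_t\le C(1+\rho)^{1+1/n}$ on $X_t$.

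\textbf{Step 2.} Put $N=-\inf u_t$. We will bound $N$, so assume that $N\ge1$. Fix $A$ with $\{\xi\le\xi_0+1\}\subset X_t^A$, and put
\[
\lambda=C_1N^{1/(n+1)},\qquad \ell=\lambda(\rho-A)-N .
\]
Then $\ell\le u_t$ on $X_t^A$. If $C_1$ is large, Step 1 gives $\ell>u_t$ on $\{\rho=A+N^{n/(n+1)}\}$. The truncation $v$ of $u_t$ by $\ell$ equals $u_t$ on $X_t^A$, and $\sup(v-\lambda\rho)\ge-\lambda A$. By \eqref{eq:Skoda} there is $C_2$ such that the compact set
\[
E=\{\xi\le\xi_0+1,\ u_t\le-C_2\lambda\}
\]
has $\mu_t(E)\le|t|$.

\textbf{Step 3.} Let $b=-\xi_0+e^{-\xi_0}$. Put $G=F_b^+(\xi)-F_b^+(\xi_0)$ on $\{\xi\ge\xi_0\}$, and $G=0$ elsewhere. Since $b<a$, we have $G-u_t\to-\infty$ at infinity. Fix $\delta>0$ so small that $\delta(\rho+C_A)<G$ on $\{\xi\ge\xi_0+1\}$. Let $\psi>0$ be the barrier of Lemma \ref{lem:small} for $E$.

The function $\max(\psi,G)-u_t$ attains its maximum at a point $q$. If $G(q)\ge\psi(q)$, then $\xi(q)>\xi_0$ and $G-u_t$ has a local maximum at $q$, contrary to Lemma \ref{lem:end}. So $\xi(q)<\xi_0+1$, and $\psi-u_t$ has a local maximum at $q$. Thus $\MA(\psi)\le\mu_t$ at $q$, which means that $q\notin E$. It follows that
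\[
N\le\psi(q)-u_t(q)\le C+C_1C_2N^{1/(n+1)} .
\]
Hence $N\le C$. Repeating Step 1 with $F^+_{a-\eps}(\xi)-u_t$ gives $u_t\ge F_a(\xi)-C$ on $\{\xi\ge\xi_0\}$.
\end{proof}

From now on $\inf u_t=1$.

\begin{cor}\label{cor:grad}
We have $|\nabla\sqrt{u_t}|\le C$. For $R\ge1$, the ball $B(p_t,R)$ lies in $X_t^A$ with $A=CR^{2n/(n+1)}$, and so it has $\mu_t$-measure at most $CR^{2n/(n+1)}$. Here $p_t$ is any point with $\rho(p_t)\le C$.
\end{cor}
\begin{proof}
We have $\Delta u_t=n$. So $u_t+\frac n2(R^2-s^2)$ is a positive harmonic function on $X_t\times(-R,R)$. The Cheng--Yau estimate gives $|\nabla u_t|\le C(u_t+R^2)/R$ for every $R>0$. At a given point take $R=\sqrt{u_t}$. The rest follows from Theorem \ref{thm:C0}.
\end{proof}

We also need two estimates for envelopes. For $A\ge1$, let $\tilde u$ be the truncation of $u_t$ by $\lambda(\rho-A)$ at the level $2A$. By Theorem \ref{thm:C0} we can take $\lambda=CA^{1/n}$, and $\tilde u=u_t$ near $X_t^A$. Recall that the Monge--Amp\`ere measure of the psh envelope of a continuous obstacle on $Y_t$ is carried by the contact set. The first estimate is a form of the orthogonality argument used in \cite{Li3}.

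\begin{lem}\label{lem:sub}
Fix $A$, $f\in\cA_k$ and $c\in\R$, and put $\psi=\max(T^{-1}\log|f|,\,k\rho-c)$. For small $\eps>0$ there is a psh function $\phi$ with $|\phi-(\lambda-k\eps)\rho|\le C$ and $\phi+\eps\psi\le u_t$ on $X_t^A$. Equality holds on $X_t^A$ outside a set of $\mu_t$-measure at most $C\eps$.
\end{lem}
\begin{proof}
Let $\phi$ be the largest element of $\cL_{\lambda-k\eps}$ below $\tilde u-\eps\psi$, and let $\Sigma$ be the contact set. The psh function $\phi+\eps\psi$ lies below $\tilde u$ and equals it on $\Sigma$. So
\[
\MA(\phi)\le\mathbf 1_\Sigma\MA(\phi+\eps\psi)\le\mathbf 1_\Sigma\MA(\tilde u).
\]
Hence the complement of $\Sigma$ has $\MA(\tilde u)$-mass at most $(\lambda^n-(\lambda-k\eps)^n)V$.
\end{proof}

\begin{lem}\label{lem:Lip}
Let $h$ be smooth and supported in $X_t^A$, with $|\nabla h|\le\Lambda$. For $\eps>0$ there is $\phi\in\cL_\lambda$ such that $h_\eps=(\phi-\tilde u)/\eps$ satisfies $|h_\eps|\le\sup|h|$ and
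\[
\int_{X_t^A}|\nabla h_\eps|^2d\mu_t\le C\Lambda^2A,\qquad \int_{X_t^A}|h-h_\eps|\,d\mu_t\le C\eps\Lambda^2A .
\]
The constant $C$ is independent of $A$, $h$ and $\eps$.
\end{lem}
\begin{proof}
Let $\phi$ be the largest element of $\cL_\lambda$ below $\tilde u+\eps h$. Then $\inf h\le h_\eps\le h$. On $Y_t$ put
\[
\Theta=\frac1{n!}\Big(\frac T{2\pi}\Big)^n\sum_{i=0}^{n-1}(dd^c\tilde u)^i\wedge(dd^c\phi)^{n-1-i},\qquad (f_1,f_2)=\int df_1\wedge d^cf_2\wedge\Theta ,
\]
where $dd^c\tilde u$ and $dd^c\phi$ denote the curvature currents. Then $\MA(\phi)-\MA(\tilde u)=\eps\,dd^ch_\eps\wedge\Theta$. The measure $\MA(\phi)$ is carried by $\{h=h_\eps\}$, so integration by parts gives
\[
0\le\int(h-h_\eps)\MA(\tilde u)=\eps\,(h-h_\eps,h_\eps).
\]
By Cauchy--Schwarz, $(h_\eps,h_\eps)\le(h,h)$, and the integral is at most $\eps(h,h)$. Since $dh\wedge d^ch\le\Lambda^2dd^c\tilde u$, we have $(h,h)\le n\Lambda^2\lambda^nV\le C\Lambda^2A$. Finally, the term $i=n-1$ of $\Theta$ shows that $n(h_\eps,h_\eps)\ge\int_{X_t^A}|\nabla h_\eps|^2d\mu_t$.
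\end{proof}

\section{The Generic Region}\label{sec:generic}

Fix a sequence $t_j\to0$, and write $X_j$, $u_j$, $\mu_j$ for the corresponding objects. A sequence of psh functions $v_j$ on $X_j$ is \emph{locally bounded} if $\limsup_j\sup_{X_j^A}|v_j|<\infty$ for each $A$.

In the coordinates $\zeta$, a subsequence then converges in $L^1_{loc}$ over $S^\circ$, and we write $v_j\to v$. The periods in $y$ tend to zero, so $v$ is a convex function of $x$ alone. Hartogs' lemma gives $v_j\le v+o(1)$ over compact sets. The averages of $v_j$ over the tori are convex and converge pointwise to $v$. By \eqref{eq:exh}, the convergence holds in measure on each $X_j^A$.

\begin{lem}\label{lem:approx}
The limit $v$ extends continuously to $S$, is Lipschitz on the bounded parts of each cell, and is a uniform limit of tropical polynomials on each $S^A$. If $v_j\le\lambda\rho+C$ for some $\lambda$, then there are tropical polynomials $P_k$ with
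\begin{equation}\label{eq:approx}
v\le P_k\le v+C(1+r)/k .
\end{equation}
\end{lem}
\begin{proof}
By truncation it suffices to treat the case $v_j\le\lambda\rho+C$, with $\lambda$ an integer. Let $\theta_\alpha$ be a basis as in Theorem \ref{thm:BL} of some $\cA_{k'}$ with $k\lambda+k_1\le k'\le Ck$. Write $\tau_\alpha=\tau_{\theta_\alpha}$.

Let $x$ be generic. Choose $q_j\in\Log^{-1}(x)$ with $v_j(q_j)\to v(x)$. Apply Lemma \ref{lem:OT} to $kv_j$ and $q_j$, and expand the resulting function as $f_j=\sum c_{\alpha,j}\theta_\alpha$. Along a subsequence, one index $\alpha$ gives the largest term at $q_j$. Hence
\[
\liminf T^{-1}\log|c_{\alpha,j}|\ge kv(x)-\tau_\alpha(x).
\]
Now let $x'$ be any generic point. On the tori over a small neighbourhood of $x'$, the basis elements are asymptotic to distinct monomials, so they are asymptotically orthogonal. The mean of $|f_j|^2$ on each such torus is therefore at least half the mean of $|c_{\alpha,j}\theta_\alpha|^2$. Combine this with the $L^2$ bound of Lemma \ref{lem:OT} and with $v_j\le v+o(1)$, and then shrink the neighbourhood. We obtain
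\[
kv(x)-\tau_\alpha(x)+\tau_\alpha(x')\le kv(x')+C_0(1+r(x')),
\]
with $C_0$ independent of $k$, $x$ and $x'$.

Put $c_\alpha=\inf_{S^\circ}(kv+C_0(1+r)-\tau_\alpha)$ and $P_k=k^{-1}\max(\tau_\alpha+c_\alpha)$, omitting the terms with $c_\alpha=-\infty$. Then \eqref{eq:approx} holds at generic points, and hence on $S^\circ$. This gives the continuous extension. The functions $\tau_\alpha/k'$ are uniformly Lipschitz on the cells of $S^A$, by \cite[Theorem 6.1]{BFJ} applied to a blow-up of $\cY$ whose dual complex contains $S^A$. So $v$ is Lipschitz there.
\end{proof}

By Theorem \ref{thm:C0} we may pass to a subsequence with $u_j\to u$ and with $a_{t_j}$ convergent.

\begin{lem}\label{lem:dom}
\begin{enumerate}
\item The function $u$ is a locally uniform limit of tropical polynomials $P$ with $0\le P\le u$ on $S$.
\item If a tropical polynomial satisfies $P\le u$ on $S$, then its lifts satisfy $P_{t_j}\le u_j+o(1)$ uniformly on $X_j$.
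\end{enumerate}
\end{lem}
\begin{proof}
(1) Fix $A$ and $0<\eps<1$. By Theorem \ref{thm:C0}, there are $\kappa>0$ and $C_\eps$ such that $\kappa\rho^{1+1/n}-C_\eps$ lies below $u_j$, and exceeds $(1-\eps)u_j$ on a level set $\{\rho=A_1\}$ with $A_1>(n+1)A$, for all large $j$. Let $\ell$ be its tangent line at $A_1$. Then $\ell\le u_j$ everywhere and $\ell\le0$ on $X_j^A$.

The truncations of $(1-\eps)u_j$ by $\ell$ subconverge to a function $v\le u$ of linear growth, which equals $(1-\eps)u$ on $S^{A-C}$. Take $P_k$ as in \eqref{eq:approx}. Since $u$ grows superlinearly, $P_k-C'/k\le u$ on all of $S$, with $C'$ independent of $k$. Take the maximum with $0$, and let $k\to\infty$, $\eps\to0$ and $A\to\infty$.

(2) Fix $\eps>0$ and $0<\delta<1$. By Theorem \ref{thm:C0}, the compact sets $E_j=\{P_{t_j}\ge u_j+\eps\}$ lie in a fixed $X_j^A$, and $\mu_j(E_j)\to0$. Let $\psi$ be the barrier of Lemma \ref{lem:small} for $E_j$. The function $P_{t_j}+\psi-u_j$ attains its maximum at a point $q$. We may assume that the maximum is positive, so $\rho(q)$ is bounded independently of $\delta$ and $j$. Near $q$, the function $P_{t_j}$ is touched from below by a pluriharmonic function. Hence $dd^c\psi\le\omega_j$ at $q$, and so $q\notin E_j$. Therefore $P_{t_j}-u_j\le\eps+C\delta$ on $X_j$.
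\end{proof}

Let $U\subset S^\circ$ be the union of all convex open sets $N$ with the following property: there are finitely many $g_i\in\cA$ such that each $\tau_{g_i}$ is affine on $N$, and the subdifferential $\partial u(N)$ lies in the interior of the cone spanned by their slopes.

\begin{lem}\label{lem:full}
The set $U$ has full measure.
\end{lem}
\begin{proof}
For generic $x$, let $\Gamma_x$ be the closed convex cone spanned by all slopes $m_x(f)$. Suppose that $u$ is differentiable at $x$ and that $\nabla u(x)$ is interior to $\Gamma_x$. Then $\nabla u(x)$ is interior to a cone spanned by finitely many slopes, so $x\in U$ by upper semicontinuity of $\partial u$. We show that this holds at almost every $x$.

Near any generic point, choose a small box $N$ and functions $g_1,\dots,g_n$ such that the $\tau_{g_i}$ are affine on $N$ with independent slopes. The slope $m$ of $f=\prod g_i$ is interior to $\Gamma_x$ for every generic $x\in N$. Apply Lemma \ref{lem:sub} to $f$, with $A$ and $c$ large, and pass to a limit $\phi$. Then $\phi+\eps\tau_f\le u$ on $N$, with equality outside a set of measure $C\eps$. At almost every point of equality,
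\[
\nabla u(x)=\nabla\phi(x)+\eps m .
\]
By Lemma \ref{lem:approx}, $\nabla\phi(x)$ is a limit of slopes of tropical monomials at $x$, so it lies in $\Gamma_x$. Thus $\nabla u(x)$ is interior to $\Gamma_x$. Now let $\eps\to0$. The boxes $N$ cover all generic points.
\end{proof}

\begin{prop}\label{prop:generic}
Let $\Sr$ be the set of points of $U$ near which $u$ is smooth. It is open and has full measure, and $\det D^2u=1$ on it. Over $\Sr$ we have $u_j\to u$ in $C^\infty_{loc}$. Part (1) of Theorem \ref{main} holds along the sequence $t_j$.
\end{prop}
\begin{proof}
We first show that $u_j\to u$ locally uniformly over $U$. Take $N$ and $g_i$ as in the definition of $U$, and let $x\in N$ be a generic point where $u$ is differentiable. By Lemma \ref{lem:dom}(1), there is a tropical monomial $\ell=k^{-1}\tau_f+c\le u$ with $\ell(x)\ge u(x)-\eps$. As $\eps\to0$, convexity forces $m_x(f)/k\to\nabla u(x)$. So for small $\eps$ we have $b\,m_x(f)=\sum b_im_x(g_i)$, with integers $b\ge1$ and $b_i\ge0$.

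Apply Lemma \ref{lem:VI} to $f^b$ and $\prod g_i^{b_i}$, and put
\[
\ell'=\ell(x)+(kb)^{-1}(\tau_\theta-\tau_\theta(x)).
\]
Then $\ell'\le\ell\le u$ on $S$. On $N$, the convex function $\ell'$ lies below an affine function and touches it at $x$, so it is affine. Its lifts therefore converge to it locally uniformly over $N$. Lemma \ref{lem:dom}(2) gives $u_j\ge\ell'-o(1)$ over compact subsets of $N$. On such a subset, finitely many functions $\ell'$ approximate $u$ from below to within $2\eps$. Together with Hartogs' lemma, this proves the uniform convergence.

In the coordinates $\zeta$ the equation reads $\det(4\partial_i\bar\partial_ku_j)=1+o(1)$, and the error tends to zero in $C^\infty_{loc}$. The Monge--Amp\`ere operator is continuous under uniform limits, so $\det D^2u=1$ on $U$ in the Alexandrov sense. At almost every point $u$ has a non-degenerate second order expansion. At such a point the small sections of $u$ are relatively compact in $U$, so $u$ is smooth nearby (see \cite[Section 2.5]{Li1}). Savin's theorem \cite{Sav}, in the form \cite[Section 2.4]{Li1}, upgrades the uniform convergence over $\Sr$ to smooth convergence.

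Multiply the metric by $T^2$. Near each torus over a compact $K\subset\Sr$, the Calabi--Yau structure then converges smoothly and uniformly to a flat one on $\R^n\times T^n$. The form $\omega_j$ is exact. On each cell we can choose the phase of $\Omega$ so that its imaginary part integrates to zero on the tori. Zhang's perturbation theorem \cite[Section 4]{Zh} then deforms the tori to a special Lagrangian fibration, as in \cite[Section 4]{Li1}. The statement about volumes follows from \eqref{eq:exh} and Corollary \ref{cor:grad}.
\end{proof}

The set $\Sr$ depends only on $u$ modulo constants, and not on the sequence.

\section{Collapsing Limits of Tian--Yau Spaces}\label{sec:limit}

\subsection{The Limit along a Subsequence}
Let $g=D^2u$ on $\Sr$. Fix $x_0\in\Sr$ and $p_j\in\Log^{-1}(x_0)$. After passing to a subsequence, $(X_j,g_j,\mu_j,p_j)$ converges to an $RCD(0,2n)$ space $(M,d,m,p)$.

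\begin{lem}\label{lem:dense}
There is an open, locally isometric embedding $\iota:(\Sr,g)\to M$ with $m=\iota_*dx$. In particular its image is dense. Every bounded subset of $M$ meets $\Sr$ inside some $S^A$.
\end{lem}
\begin{proof}
Let $x\in\Sr$ and $q_j\in\Log^{-1}(x)$. We claim that $R_j=d(p_j,q_j)/2$ is bounded. If not, assume that $R_j\to\infty$, and let $h_j$ be a smoothing of $(1-d(p_j,\cdot)/R_j)_+$. By Corollary \ref{cor:grad}, Lemma \ref{lem:Lip} applies with $\eps=1$, $\Lambda=2/R_j$ and $A=CR_j^{2n/(n+1)}$. Here $\Lambda^2A\to0$.

The resulting functions $\phi_j$ are locally bounded, and a limit $\phi$ has $\nabla(\phi-u)=0$ on $\Sr$. By Lemma \ref{lem:approx}, $\phi-u$ is continuous on $S$ and locally Lipschitz on cells. As $S$ is connected, $\phi-u$ is constant. But the $L^1$ estimate in Lemma \ref{lem:Lip} shows that it equals $1$ near $x_0$ and $0$ near $x$. This proves the claim.

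After a further subsequence, the tori over each $x\in\Sr$ converge to a point $\iota(x)$. Small balls centred on these tori stay over a neighbourhood of $x$. So Proposition \ref{prop:generic} shows that $\iota$ is an open, locally isometric embedding which preserves the measure. The remaining assertions follow from \eqref{eq:exh} and Corollary \ref{cor:grad}.
\end{proof}

We regard $\Sr$ as a subset of $M$. The function $\sqrt u$ extends to an unbounded Lipschitz function on $M$. So $M$ is non-compact, and $m(B(p,R))\le CR^{2n/(n+1)}$ for $R\geq1$.

\begin{lem}\label{lem:RCD}
The space $(M,d,m)$ is $RCD(0,n)$, and $m=\mathcal H^n$.
\end{lem}
\begin{proof}
Since $\det D^2u=1$, the measure $m$ is the Riemannian volume on the open set $\Sr$ of full measure. By locality of the Hessian, every test function satisfies $\Delta f=\tr\operatorname{Hess}f$ almost everywhere. The improved Bochner inequality \cite{Gig2} then gives
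\[
\Gamma_2(f)\ge|\operatorname{Hess}f|^2m\ge n^{-1}(\Delta f)^2m .
\]
So $M$ is $RCD(0,n)$ by \cite{EKS}. Its essential dimension is $n$, so $m$ is a constant multiple of $\mathcal H^n$ by \cite{BGHZ}. Comparing on $\Sr$ shows that the constant is $1$.
\end{proof}

\begin{lem}\label{lem:Sob}
Let $v_j\to v$ be a locally bounded sequence of psh functions. Then $\int_{X_j^A}|\nabla v_j|^2d\mu_j$ is bounded in terms of $A$ and of $\sup|v_j|$ on a fixed larger set $X_j^{A'}$. Moreover $v\in W^{1,2}_{loc}(M)$. Suppose that $\eta_j\geq0$ are uniformly Lipschitz, have uniformly bounded supports, and converge uniformly to $\eta$. Then
\begin{equation}\label{eq:pair}
-\int_M\langle\nabla v,\nabla\eta\rangle\,dm=\lim_j\int_{X_j}\eta_j\,\Delta v_j\,d\mu_j .
\end{equation}
In particular $v$ is subharmonic on $M$, and $\Delta u=n$.
\end{lem}
\begin{proof}
The energy bound is the Caccioppoli inequality for subharmonic functions, with a cut-off function of $\sqrt{u_j}$. Lower semicontinuity of the Cheeger energy \cite[Theorem 6.8]{GMS} gives $v\in W^{1,2}_{loc}(M)$.

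Over compact $K\subset\Sr$ we have $\nabla v_j\to\nabla v$ in $L^1$, by the compactness theorem for subharmonic functions. There the gradients $\nabla\eta_j$ converge weak-$*$ in $L^\infty$. The contribution to $\int\langle\nabla v_j,\nabla\eta_j\rangle d\mu_j$ from outside $\Log^{-1}(K)$ is small for large $K$, by the energy bound and \eqref{eq:exh}. This proves \eqref{eq:pair}.
\end{proof}

\subsection{Uniqueness of the Limit}

\begin{prop}\label{prop:unique}
Any two subsequential limits $u,u'$ of $u_t$ differ by a constant.
\end{prop}
\begin{proof}
Let $x$ be a generic point with $r(x)$ large. Setting $z_n=0$ moves the torus over $x$ into $D_t$ by a distance at most $|t|^{r(x)-C}$, onto the torus over a generic point of the skeleton of $D$. The gradient of $\chi$ is tame. So $\xi$ converges on $\Log^{-1}(x)$ as $t\to0$, to a number $\xi(x)$ which does not depend on the sequence. By Theorem \ref{thm:C0}, for large $r$ we have
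\[
u=F_a(\xi)+O(1),\qquad u'=F_{a'}(\xi)+O(1),
\]
where $F$ is formed with the limit of $\beta_t$. Exchanging the two sequences if necessary, assume that $a'\le a$. Then $u'\le u+C$ on $S$.

We work on the sequence $X_j$ and the space $M$ belonging to $u$. By Lemma \ref{lem:dom}(1), $u'$ is a limit of tropical polynomials $P$ with $0\le P\le u'$. By Lemma \ref{lem:dom}(2), their lifts to $X_j$ are at most $u_j+C+1$ for large $j$. A diagonal argument gives a locally bounded sequence of psh functions $u_j'$ on $X_j$ with $u_j'\to u'$.

The measures $\Delta u_j'\,\mu_j$ are non-negative. On the intersection of the two regular sets, which is open and has full measure, they converge to
\[
\tr\big((D^2u)^{-1}D^2u'\big)\,dx\ge n\,dx .
\]
The inequality holds because both determinants equal $1$. So \eqref{eq:pair} gives $\Delta u'\ge n=\Delta u$ on $M$.

Thus $G=u-u'+C+1\ge1$ is superharmonic on $M$. Test against $\eta^2/G$, where $\eta$ is a Lipschitz cut-off function for $B(p,R)$ in $B(p,2R)$. We get
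\[
\int\eta^2|\nabla\log G|^2dm\le4\int|\nabla\eta|^2dm\le CR^{-2/(n+1)} .
\]
Letting $R\to\infty$ shows that $G$ is constant.
\end{proof}

Let $\cW$ be the space of functions on $\Sr$ which, for every $A$, are limits of linear combinations of tropical polynomials in the norm
\[
\Big(\int_{\Sr\cap S^A}(h^2+|\nabla h|_g^2)\,dx\Big)^{1/2}.
\]
Every tropical polynomial is bounded below on $S$. So it is the limit of a locally bounded sequence, namely the maximum of its lift and a constant. Lemmas \ref{lem:dense} and \ref{lem:Sob} show that it has finite norms, and that $\cW\subset W^{1,2}_{loc}(M)$.

\begin{prop}\label{prop:dist}
For $x\in\Sr$ and $R>0$, the function $(R-d(x,\cdot))_+$ belongs to $\cW$. For $x,x'\in\Sr$,
\begin{equation}\label{eq:d}
d(x,x')=\sup\{h(x)-h(x'):\ h\in\cW,\ |\nabla h|_g\le1\text{ on }\Sr\}.
\end{equation}
\end{prop}
\begin{proof}
Consider tropical polynomials with $-c\le P\le u+c$ for a fixed $c$. By Lemmas \ref{lem:dom}(2) and \ref{lem:Sob}, their norms on $S^A$ are bounded in terms of $c$ and $A$. A closed subspace of a Hilbert space is weakly closed, so their locally uniform limits belong to $\cW$. This applies to $u$ by Lemma \ref{lem:dom}(1). By \eqref{eq:approx}, it also applies to the limit of any sequence with $-C\le v_j\le\lambda\rho+C$.

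Let $h=(R-d(x,\cdot))_+$. Apply Lemma \ref{lem:Lip}, with $A$ large and $\Lambda=2$, to smoothings of the corresponding functions on $X_j$. In the limit we obtain functions $(\phi-u)/\eps\in\cW$. On $S^{A-C}$ their norms are bounded independently of $\eps$, and they converge to $h$ in $L^1$ as $\eps\to0$. Hence $h\in\cW$. This gives the inequality $\le$ in \eqref{eq:d}.

Conversely, a function in $W^{1,2}_{loc}(M)$ whose gradient has length at most $1$ almost everywhere has a $1$-Lipschitz representative, by the Sobolev-to-Lipschitz property \cite{AGS}.
\end{proof}

The right-hand side of \eqref{eq:d} depends only on $D^2u$ on $\Sr$, and $\Sr$ is dense in $M$. By Proposition \ref{prop:unique}, the space $(M,d,m)$ is therefore independent of the sequence.

\subsection{The Topology of the Limit}
Fix $0\neq f\in\cA$ and $y\in\Sr$. Write $B_s=B(y,s)\subset M$, and put
\[
\mathsf h(s)=\sup_{B_s\cap\Sr}\tau_f,\qquad \vartheta(s)=s^{-n}m(B_s).
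\]
By Lemma \ref{lem:RCD} and Bishop--Gromov, $\vartheta$ is non-increasing. The mean value and weak Harnack inequalities hold on $M$ \cite{Stu}. Applying the latter to the superharmonic function $\mathsf h(2s)-\tau_f$ gives
\begin{equation}\label{eq:Harnack}
\mathsf h(s)-\mathsf h(s/2)\le C_0\big(\mathsf h(2s)-\mathsf h(s)\big).
\end{equation}
At almost conical scales, plurisubharmonicity gives much more.

\begin{lem}\label{lem:three}
There is $C_1=C_1(n)$ with the following property. For each $Q\ge100$ there is $\eps=\eps(n,Q)>0$ such that, if $\vartheta(4Qs)\ge(1-\eps)\vartheta(2Qs)$, then
\[
\mathsf h(2s)-\mathsf h(s)\le C_1Q^{-1}\big(\mathsf h(Qs)-\mathsf h(s)\big).
\]
\end{lem}
\begin{proof}
Rescale the metrics, potentials and measures so that $s=1$ and $m(B_1)=1$. We write $\Psi$ for quantities that tend to zero with $\eps$ when $n$ and $Q$ are fixed. Estimates on $X_j$ are meant for large $j$, on balls centred over $y$.

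\textbf{Step 1: an approximate cone potential.} Let $\varrho=d(y,\cdot)$. By Laplacian comparison \cite{Gig1}, $\sigma=nm-\Delta(\varrho^2/2)$ is a non-negative measure. For almost every $R$ we have $\sigma(B_R)=-R^{n+1}\vartheta'(R)$. So we can choose $R\in(2Q,4Q)$ with $\sigma(B_R)\le\Psi$.

Solve $\Delta b=n$ on $B_R$ with $e=\varrho^2/2-b\in W^{1,2}_0(B_R)$. Then $0\le e\le C(Q)$, by the maximum principle and Moser iteration. Hence $\int|\nabla e|^2dm=\int e\,d\sigma\le\Psi$.

The function $b-u$ is harmonic. By \cite{AH}, along a subsequence it is a strong $W^{1,2}$ limit of harmonic functions on the balls $B_{3Q/2}\subset X_j$. Adding $u_j$, we get functions $b_j\to b$ with $\Delta b_j=n$. The Cheng--Yau estimate gives $|\nabla b_j|\le C(Q)$ on $B_Q$. With the Poincar\'e inequality for $e$, it follows that
\begin{equation}\label{eq:cone}
\sup_{B_Q}|b_j-\varrho^2/2|+\int_{B_Q}\big||\nabla b_j|^2-2b_j\big|\,d\mu_j\le\Psi .
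\end{equation}

\textbf{Step 2: its Hessian.} Put $W=\nabla b_j$ and $H=\nabla^2b_j$. Let $\omega$ be a cut-off function on $B_Q$ with bounded Laplacian, equal to $1$ on $B_{Q/2}$ \cite{CC}. Bochner's formula $\frac12\Delta|W|^2=|H|^2$ and \eqref{eq:cone} give
\begin{equation}\label{eq:Bochner}
\int\omega\,(|H|^2-n)\,d\mu_j\le\Psi .
\end{equation}
Over a compact $K\subset\Sr$, let $\Pi$ be the orthogonal projection onto the normal spaces of the tori. By elliptic regularity, $b_j$ converges smoothly there to a function of $x$. The tori of the semi-flat metric are Lagrangian, and they are minimal because $\det D^2u=1$. Therefore, over $K$,
\[
\tr(H\Pi)=n+o(1),\qquad \Pi W=W+o(1),\qquad \Pi JW=o(1).
\]
So $|H-\Pi|^2=|H|^2-n+o(1)$ over $K$. Take $K$ large in \eqref{eq:exh}. Then \eqref{eq:Bochner} bounds by $\Psi$ both the integral of $\omega|H-\Pi|^2$ over $\Log^{-1}(K)$ and the integral of $\omega|H|^2$ over the complement. Hence
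\begin{equation}\label{eq:H}
\int_{B_{Q/2}}|HW+JHJW-W|^2d\mu_j\le\Psi .
\end{equation}

\textbf{Step 3: radial convexity.} We may assume that $\mathsf h(Q)>\mathsf h(1)$. Put
\[
v_j=\frac{\big(T^{-1}\log|f|-\mathsf h(1)\big)_+}{\mathsf h(Q)-\mathsf h(1)} .
\]
These functions are psh. Their limit $v$ vanishes on $B_1$, and $0\le v\le1$ on $B_Q$. The mean value inequality for $(v_j-1)_+$ gives $v_j\le2$ on $B_{Q/2}$. So the energy of $v_j$ on $B_{Q/3}$ is at most $C(Q)$.

Let $\Xi\ge0$ be smooth and supported in $[1/2,Q/4]$. Define $\eta$ by $\eta(\varrho^2/2)=\varrho^{-n-1}\Xi(\varrho)$. Since $v_j$ is psh, $\nabla^2v_j(W,W)+\nabla^2v_j(JW,JW)\ge0$. Multiply this by $\eta(b_j)$ and integrate by parts over $B_Q$. As $\operatorname{div}(\eta(b_j)JW)=0$, we obtain
\[
\int\big\langle\nabla v_j,\ (\eta'|W|^2+n\eta)W+\eta\,(HW+JHJW)\big\rangle\,d\mu_j\le0 .
\]
Put $\kappa(b)=2b\eta'(b)+(n+1)\eta(b)$. By \eqref{eq:cone} and \eqref{eq:H}, $\int\kappa(b_j)\langle\nabla v_j,W\rangle d\mu_j\le\Psi$. Integrating by parts again gives
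\[
\int v_j\,(2b_j\kappa'(b_j)+n\kappa(b_j))\,d\mu_j\ge-\Psi .
\]
At $b=\varrho^2/2$ we have $2b\kappa'+n\kappa=\varrho^{1-n}\Xi''(\varrho)$. In the limit,
\[
\int v\,\varrho^{1-n}\,\Xi''(\varrho)\,dm\ge-\Psi .
\]
Choose $\Xi$ to be a smoothed tent function, with $\Xi''\le-1$ on $[1,4]$, $\Xi''\le0$ on $[4,Q/8]$, and $|\Xi''|\le CQ^{-2}$ on $[Q/8,Q/4]$. Since $v=0$ on $B_1$ and $m(B_Q)\le Q^n$, we get $\int_{B_4}v\,dm\le C/Q+\Psi$, where $C=C(n)$. For small $\eps$, the mean value inequality gives $v\le C_1/Q$ on $B_2$.
\end{proof}

\begin{prop}\label{prop:Holder}
Each $\tau_f$ extends from $\Sr$ to a locally H\"older continuous function on $M$.
\end{prop}
\begin{proof}
Let $y$ range over the points of $\Sr$ in a bounded subset of $M$. Fix $Q=2^q\geq100$ with $C_1q/Q\le1/3$, and put $\delta_i=\mathsf h(2^{1-i})-\mathsf h(2^{-i})$. Call $i\geq1$ good if the hypothesis of Lemma \ref{lem:three} holds for $s=2^{-i}$.

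On $(0,4Q]$ the monotone function $\vartheta$ is bounded above and below by positive constants. So the number of bad indices is bounded independently of $y$. For good $i$, Lemma \ref{lem:three} gives $\delta_i\le C_1Q^{-1}\sum_{l=0}^{q-1}\delta_{i-l}$, and hence
\[
\delta_i\le\tfrac13\max_{1\le l<q}\delta_{i-l}.
\]
For bad $i$, \eqref{eq:Harnack} gives $\delta_i\le C_0\delta_{i-1}$. Iterating these two inequalities, we find $\delta_i\le C3^{-i/q}$. Since $\tau_f$ is continuous at $y$, summation yields $\mathsf h(s)-\tau_f(y)\le Cs^\alpha$ for $s\le1$, with $\alpha>0$ and $C$ independent of $y$. This is the H\"older estimate.
\end{proof}

\begin{prop}\label{prop:homeo}
The map $\iota$ extends to a homeomorphism $S\to M$.
\end{prop}
\begin{proof}
Let $\sigma$ be the part of a cell that lies in $S^A$. By Lemma \ref{lem:approx}, $u$ is convex and Lipschitz on $\sigma$, so $\tr D^2u$ is integrable over $\sigma\cap\Sr$. The Euclidean gradient satisfies $|Dh|\le(\tr D^2u)^{1/2}|\nabla h|_g$. So every $h\in\cW$ is a limit in $W^{1,1}(\sigma)$ of functions that are continuous on $S$, and the same approximating sequence works for all cells. In particular, the traces of $h$ from two cells agree on a common facet.

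Let $h=(R-d(x,\cdot))_+$, which lies in $\cW$ by Proposition \ref{prop:dist}. For a vector $e$ we have $|\partial_eh|\le D^2u(e,e)^{1/2}$ almost everywhere. Integrate along almost every segment parallel to $e$, and use Cauchy--Schwarz and the Lipschitz bound for $u$. As $h$ is continuous on $\Sr$, this gives
\[
d(x,x')\le C_A|x-x'|^{1/2}\qquad\text{for }x,x'\in\sigma\cap\Sr .
\]
So $\iota$ extends continuously to each closed cell. The functions $h$ separate the points of $M$, so the extensions from two cells agree on a common facet. Two cells through a point are joined by a chain of such facets through that point. Hence $\iota$ extends to a continuous map $S\to M$.

The function $u$ is proper on $S$ and continuous on $M$, so $\iota$ is proper. Its image is closed and dense, so it is onto. Suppose that $\iota(x)=\iota(x')$. Each $\tau_f$ is continuous on $S$, and also on $M$ by Proposition \ref{prop:Holder}. So $\tau_f(x)=\tau_f(x')$ for all $f\in\cA$. Then $x$ and $x'$ are the same valuation. A proper continuous bijection between these spaces is a homeomorphism.
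\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor:scales}]
Every sequence $t_j\to0$ has a subsequence to which Sections \ref{sec:generic} and \ref{sec:limit} apply. By Propositions \ref{prop:unique} and \ref{prop:dist}, the function $u$ modulo constants, the set $\Sr$ and the space $(M,d,m)$ do not depend on the subsequence. So the convergence statements hold as $t\to0$. Part (1) is Proposition \ref{prop:generic}. Part (2) follows from Lemma \ref{lem:dense} and Proposition \ref{prop:homeo}, and part (3) is Lemma \ref{lem:RCD}.

In the coordinates $c_t(\zeta-\zeta(p_t))$, part (1) shows that $c_t^2g_t$ converges smoothly to the constant metric defined by $D^2u(x_0)$. The imaginary directions have period $2\pi c_t/T$. This gives the corollary.
\end{proof}

The set $\Sr$ depends on the model $\cY$ and omits the facets, so the limit metric should be smooth on a larger set. Following \cite{KS,GW}, we expect the following.

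\begin{conj}\label{conj}
Outside a closed set of Hausdorff dimension at most $n-2$, the space $(S,d)$ is a smooth Monge--Amp\`ere manifold with an integral affine structure.
\end{conj}

\begin{rk}\label{rk:limits}
We do not prove Conjecture \ref{conj}, and we do not extend the special Lagrangian fibrations over the singular set. We treat the original, exact Tian--Yau metrics in algebraic one-parameter families. For surfaces, Theorem \ref{thm:LT} also covers certain non-exact classes and sequences, and it describes the singular points. Theorem \ref{main} does not replace that finer information.
\end{rk}

\end{document}
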